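\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bU}{\bar U}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Square-root fluctuations of unipotent flows in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the size of the ergodic integrals of smooth functions along unipotent flows on finite volume quotients of simple Lie groups of higher rank. For all functions outside a closed subspace of infinite codimension, almost every orbit has deviation exponent exactly $\frac12$. If the generator satisfies $(\ad U)^3\ne0$, then the integrals have order $\sqrt T$ in measure, their limit laws have Gaussian moments up to an order that grows with the nilpotency degree of $\ad U$, and a smooth measurable coboundary is an $L^2$ coboundary.

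The main ingredient is a square function estimate obtained from shearing along the centralizer. We combine it with the restriction of $L^2(\Gamma\backslash G)$ to a copy of $SL(2,\R)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
Let $G$ be a connected simple linear Lie group of real rank at least $2$, let $\Gamma\subset G$ be a lattice, and let $\mu$ be the invariant probability measure on $X=\Gamma\backslash G$. A nonzero nilpotent element $U\in\mathfrak g$ generates the unipotent flow $x\mapsto xu_t$, where $u_t=\exp(tU)$. For a function $f$ of mean zero, the ergodic integrals
\[
S_Tf(x)=\int_0^Tf(xu_t)\,dt
\]
are $o(T)$ almost everywhere. We ask for their true size.

For the horocycle flow of a compact hyperbolic surface, the answer is due to Flaminio and Forni \cite{FF} and to Bufetov and Forni \cite{BF}; see also \cite{Bu,Rav}. The integrals of a generic function grow like a power of $T$ determined by the Laplace spectrum, and their limit laws have compact support. Tang \cite{Ta} obtained results of this kind on compact quotients of $SO(n,1)$ with a small Laplace eigenvalue, by finding a complementary series of $SO(2,1)$ inside $L^2(X)$. In these works a lower bound in $L^2$ becomes a lower bound in measure because it is matched by a \emph{pointwise} upper bound.

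No such pointwise bound is known in higher rank, and it is false when some orbit fails to equidistribute. Decay of correlations gives almost everywhere upper bounds, and effective equidistribution \cite{LMW} gives a small power saving on individual orbits in some cases. The variance of $S_Tf$ can be computed, but it might be carried by a set whose measure tends to zero. The central limit theorem of \cite{BG} does not apply to unipotent subgroups, and the Gaussian limits in zero entropy of \cite{DDKN,GB} concern specially constructed systems. We know of no earlier lower bound, almost everywhere or in measure, for general smooth functions over a unipotent flow in the present setting.

Let $W^\infty_0(X)$ be the space of real functions of mean zero all of whose derivatives along $\mathfrak g$ lie in $L^2(X)$. For compact $X$ these are just the smooth functions of mean zero. Let $K\subset G$ be a maximal compact subgroup that contains the rotation group of an $\mathfrak{sl}_2$-triple through $U$. Our first result holds for every $U$.

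\begin{thm}\label{A}
For $f\in W_0^\infty(X)$, exactly one of the following holds.
\begin{enumerate}
\item[(a)] We have $\limsup_{T\to\infty}T^{-1/2}\|S_Tf\|_2>0$, and
\[
\limsup_{T\to\infty}\frac{\log|S_Tf(x)|}{\log T}=\frac12\qquad\text{for $\mu$-a.e. }x.
\]
\item[(b)] We have $\|S_Tf\|_2=O(\log T)$.
\end{enumerate}
The functions satisfying \textup{(b)} form a closed subspace of infinite codimension, which contains no nonzero $K$-invariant function.
\end{thm}

To describe $S_Tf$ at a given time, let the \emph{height} of $U$ be the largest integer $d$ with $(\ad U)^d\neq0$. Always $d\ge2$. In $\mathfrak{sl}_n(\R)$ we have $d=2b-2$, where $b$ is the size of the largest Jordan block of $U$. There the condition $d\ge3$ means $U^2\ne0$. Let $\gamma_q$ denote the $q$-th moment of the standard normal law.

\begin{thm}\label{B}
Assume $d\ge3$, and let $k=2\lfloor (d+1)/2\rfloor$. For $f\in W_0^\infty(X)$ the integral
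\[
\sigma(f)^2=\int_\R\int_Xf(xu_t)f(x)\,d\mu(x)\,dt
\]
converges, and \textup{(a)} holds if and only if $\sigma(f)>0$. Every weak limit $\nu$ of the laws of $T^{-1/2}S_Tf$ as $T\to\infty$ satisfies
\[
\int y^q\,d\nu=\gamma_q\sigma(f)^q\quad(1\le q<k),\qquad \int y^k\,d\nu\le\gamma_k\sigma(f)^k .
\]
\end{thm}

\begin{cor}\label{C}
Assume $d\ge3$ and $\sigma=\sigma(f)>0$. Then
\[
\liminf_{T\to\infty}\mu\bigl\{|S_Tf|>\sigma\sqrt{T/2}\bigr\}\ge\tfrac1{12}.
\]
Moreover, with $\mathcal N$ the standard normal distribution function and $C$ an absolute constant,
\[
\limsup_{T\to\infty}\ \sup_{y\in\R}\bigl|\mu\{S_Tf\le y\sigma\sqrt T\}-\mathcal N(y)\bigr|\le Cd^{-1/2}.
\]
\end{cor}
\begin{proof}
The laws of $S_Tf/(\sigma\sqrt T)$ are tight, so it suffices to consider a weak limit. It has second moment $1$ and fourth moment at most $3$, and the first claim follows from the Paley--Zygmund inequality. By Taylor's formula, its characteristic function differs from $e^{-\xi^2/2}$ by at most $2\gamma_k|\xi|^k/k!\le2(e\xi^2/k)^{k/2}$. Esseen's smoothing inequality \cite[XVI.3]{Fe} on the interval $|\xi|\le\sqrt{k/2e}$ gives the second claim.
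\end{proof}

Lower bounds in measure are closely tied to the cohomological equation. We call $f$ a \emph{measurable (respectively $L^2$) coboundary} if there is a measurable (respectively $L^2$) \emph{transfer function} $h$ such that, for every $T$,
\[
S_Tf(x)=h(xu_T)-h(x)\qquad\text{for $\mu$-a.e. }x.
\]
Representation theory detects $L^2$ solutions, as in \cite{FF,Wa}. The rigidity theorems for time-changes \cite{Ra86,Ta,AFR,LW}, on the other hand, produce solutions that are only measurable. For horocycle flows and Heisenberg nilflows this gap can be bridged \cite{FF,AFU}. In higher rank we obtain the following theorem of Liv\v{s}ic type.

\begin{thm}\label{D}
Assume $d\ge3$. If $f\in W_0^\infty(X)$ is a measurable coboundary, then it is an $L^2$ coboundary.
\end{thm}

Let $\tau$ be a function of mean $1$, bounded between two positive constants. The \emph{time-change} by $\tau$ is the flow generated by $U/\tau$. It preserves $\tau\,d\mu$.

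\begin{cor}\label{E}
Assume that $G$ has trivial center, $d\ge3$ and $\tau-1\in W_0^\infty(X)$. The time-change by $\tau$ is measurably conjugate to the unipotent flow if and only if $\tau-1$ is an $L^2$ coboundary. This never happens when $\tau$ is a nonconstant function on the locally symmetric space $\Gamma\backslash G/K$.
\end{cor}
\begin{proof}
A transfer function $h$ gives the conjugacy $x\mapsto xu_{h(x)}$. Conversely, a conjugacy $\Psi$ satisfies $\Psi(xu_t)=\Psi(x)u_{S_t\tau(x)}$, so it is an even Kakutani equivalence of the unipotent flow with itself, with cocycle $S_t\tau$. By Lindenstrauss and Wei \cite[Theorem 1.1]{LW}, the cocycle of such an equivalence is measurably cohomologous to $t$ unless $U$ lies in an ideal isomorphic to $\mathfrak{sl}_2(\R)$. Hence $\tau-1$ is a measurable coboundary, and Theorem \ref{D} applies. The last claim follows from Theorem \ref{A}.
\end{proof}

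\begin{rem}
The assumption on the height cannot simply be dropped. In Section \ref{s:ex} we give, for a root subgroup of $SL(n,\R)$, an unbounded $f\in W_0^\infty(X)$ that satisfies (a) and is a measurable coboundary. We do not decide whether Theorem \ref{D} holds for $d=2$ on compact quotients. Nor do we prove a central limit theorem for a fixed flow.
\end{rem}

The plan of the proof comes from \cite{Ta}: restrict $L^2(X)$ to a copy of $SL(2,\R)$, exploit the shearing of nearby orbits along the centralizer of $U$, and turn a lower bound in $L^2$ into one in measure by means of a stronger norm. The new point is that shearing itself supplies the stronger norm. Nearby orbits separate along a central direction $Z$ according to an arbitrary polynomial of degree at most $d$. Such a polynomial can move any one of $d+1$ points of an orbit while fixing the others. For a high $Z$-derivative, this yields a bound in $L^k$ that replaces the pointwise bound.

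\subsection{Structure of the paper}
Section \ref{s:pre} collects the decay estimates and introduces renormalized ergodic integrals. In Section \ref{s:res} we restrict to $SL(2,\R)$ and analyze case (b). The dichotomy found there is essentially that of \cite{FF}, and we derive it by the differential equation method of \cite{Ra87,Bu,Rav}. In Section \ref{s:dev} we prove Theorem \ref{A}, using a second moment argument like those for shrinking targets in \cite{Ke}. In Section \ref{s:mom} we prove Theorem \ref{B}. Shearing was used for multiple mixing by Marcus \cite{Ma}, and the passage from vanishing correlations to a square function is the superorthogonality argument of harmonic analysis \cite{Pi}. Section \ref{s:cob} contains the proof of Theorem \ref{D} and the example.

\section{Preliminaries}\label{s:pre}
\subsection{Definitions}
Write $\pi(g)f(x)=f(xg)$, and let $\mathfrak g$ act by the corresponding derivations. Let $L^2_0(X)$ be the space of $L^2$ functions of mean zero, and let $C_b^\infty(X)$ be the space of real functions that are bounded together with all their derivatives. The notation $a\ll b$ means $a\le Cb$. The constant may depend on the flow, on $f$ and on fixed exponents, but not on the length of the orbit segment.

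Fix the triple through $U$ in the form
\[
[A,U]=U,\qquad[A,\bU]=-\bU,\qquad[U,\bU]=2A .
\]
It generates a subgroup $H\subset G$, which is a quotient of $SL(2,\R)$ because $G$ is linear. Its rotation group is $\exp\R(U-\bU)$. With $a_s=\exp(sA)$ and $\bar u_t=\exp(t\bU)$ we have
\[
a_su_ta_{-s}=u_{e^st},\qquad a_s\bar u_ta_{-s}=\bar u_{e^{-s}t}.
\]
The height $d$ is the largest eigenvalue of $\ad(2A)$. Thus $\|\Ad a_s\|\asymp e^{d|s|/2}$ and $\|\Ad u_t\|\asymp(1+|t|)^d$. We shall use the Sobolev norms \emph{along $H$},
\[
\|F\|_{1,p}=\|F\|_p+\|UF\|_p+\|AF\|_p+\|\bU F\|_p .
\]

\subsection{Decay of matrix coefficients}
We quote Oh's bound \cite[Theorem 1.1]{Oh}, for the strongly orthogonal system consisting of the highest root, after summation over $K$-types. There is an $L^2$-Sobolev norm $\mathcal S$ such that for every $\gamma<\frac12$,
\begin{equation}\label{oh}
|\langle\pi(g)f,f'\rangle|\ll\|\Ad g\|^{-\gamma}\mathcal S(f)\mathcal S(f'),\qquad f,f'\in W_0^\infty(X).
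\end{equation}
In particular every unbounded one-parameter subgroup is mixing.

Since $d\ge2$, these coefficients lie in $L^{2+\epsilon}(H)$ for every $\epsilon>0$. By \cite{CHH}, the restriction of $L^2_0(X)$ to $H$ is therefore tempered, and the coefficients of unit weight vectors are bounded by the Harish-Chandra function of $H$. Summing over weights, we get
\begin{equation}\label{temp}
|\langle\pi(u_t)F,F'\rangle|\ll(1+|t|)^{-1+\epsilon}\|F\|_{1,2}\|F'\|_{1,2},\qquad F,F'\in L^2_0(X).
\end{equation}
It is important that \eqref{temp} requires no regularity transverse to $H$. A tempered representation of $H$ has no almost invariant vectors, so we also have
\begin{equation}\label{poinc}
\Bigl\|F-\int F\,d\mu\Bigr\|_2\ll\sup_{|t|\le1}\bigl(\|\pi(u_t)F-F\|_2+\|\pi(\bar u_t)F-F\|_2\bigr),\qquad F\in L^2(X).
\end{equation}

\begin{lem}\label{avg}
For $2\le p<\infty$ there is $c>0$ with the following property. If $J$ is a finite set of integers and the functions $\Phi_j$, $j\in J$, have mean zero, then
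\[
\Bigl\|\frac1{|J|}\sum_{j\in J}\pi(u_j)\Phi_j\Bigr\|_p\ll|J|^{-c}\max_j\|\Phi_j\|_{1,p}.
\]
\end{lem}
\begin{proof}
Let $P_\delta$ be convolution with a standard smooth probability density supported in the $\delta$-ball of $H$. Then $\|P_\delta\Phi-\Phi\|_p\ll\delta\|\Phi\|_{1,p}$ and $\|P_\delta\Phi\|_{1,2}\ll\delta^{-1}\|\Phi\|_2$. Give $J$ the uniform probability measure, and consider the operator
\[
L^p(J\times X)\to L^p(X),\qquad(\Phi_j)\mapsto\frac1{|J|}\sum_j\pi(u_j)P_\delta\Bigl(\Phi_j-\int\Phi_j\,d\mu\Bigr).
\]
Its norm is at most $2$ for $p=\infty$. By \eqref{temp} with $\epsilon=\frac12$, its norm is $O(\delta^{-1}|J|^{-1/4})$ for $p=2$. Take $\delta=|J|^{-1/8}$ and apply the Riesz--Thorin theorem.
\end{proof}

\subsection{Renormalized integrals}
For a bounded real weight $\psi$ of compact support, put
\begin{align*}
Y_T(\psi,f)&=T^{-1/2}\pi(a_{-\log T})\int\psi(t/T)\pi(u_t)f\,dt\\
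&=T^{1/2}\int\psi(t)\pi(u_ta_{-\log T})f\,dt .
\end{align*}
Then $Y_T(\one_{[0,1]},f)$ has the same law as $T^{-1/2}S_Tf$, and
\begin{equation}\label{var}
\|Y_T(\psi,f)\|_2^2=\int_\R\langle\pi(u_t)f,f\rangle\int_\R\psi(s+t/T)\psi(s)\,ds\,dt .
\end{equation}
For smooth weights, the derivatives of $Y_T$ along $H$ are integrals of the same kind.

\begin{lem}\label{der}
For $\psi\in C_c^\infty(\R)$ we have
\begin{align*}
UY_T(\psi,f)&=-Y_T(\psi',f),\\
AY_T(\psi,f)&=Y_T(\psi,Af)-Y_T((t\psi)',f),\\
\bU Y_T(\psi,f)&=T^{-1}Y_T(\psi,\bU f)-2Y_T(t\psi,Af)+Y_T((t^2\psi)',f).
\end{align*}
Consequently $\|Y_T(\psi,f)\|_{1,2}\ll T^\epsilon$ for $f\in W_0^\infty(X)$, $T\ge1$ and every $\epsilon>0$.
\end{lem}
\begin{proof}
We have $\Ad(u_{-t})A=A+tU$ and $\Ad(u_{-t})\bU=\bU-2tA-t^2U$, as well as $\bU\pi(a_{-s})=e^{-s}\pi(a_{-s})\bU$. Insert these in the second expression for $Y_T$, and integrate the terms containing $U$ by parts. The last claim follows from \eqref{var} and \eqref{temp}.
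\end{proof}

\section{Restriction to $SL(2,\R)$}\label{s:res}
\subsection{The Casimir equation}
The Casimir operator of $H$ is $\Omega=A^2-A+U\bU$. It is essentially self-adjoint on $H$-smooth vectors, and its spectral projections commute with $\pi(H)$. Since $L_0^2(X)$ is tempered, the spectrum of $\Omega$ on it lies in
\[
(-\infty,-\tfrac14]\cup\{0\}\cup[\tfrac34,\infty).
\]
The first part comes from the principal series and the limits of discrete series. The point $0$ comes from the discrete series of weight $2$, and the last part from those of higher weight. For $f\in W_0^\infty(X)$, let $f_0$ be the projection of $f$ to $\ker\Omega$. It is an $H$-smooth vector.

\begin{lem}\label{ker}
There is $\varphi\in L^2(X)$ with $\bU\varphi\in L^2(X)$ and $U\varphi=(A-1)f_0$. Moreover $\|S_Tf_0\|_2=O(\log T)$.
\end{lem}
\begin{proof}
Let $\varphi_n=-\int_0^ne^{-s}\pi(a_{-s})\bU f_0\,ds$. Both $\varphi_n$ and
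\[
\bU\varphi_n=-\int_0^ne^{-2s}\pi(a_{-s})\bU^2f_0\,ds
\]
converge in $L^2$. Put $\varphi=\lim\varphi_n$. Since $U\bU f_0=-A(A-1)f_0$, we have
\[
U\varphi_n=\int_0^n\pi(a_{-s})A(A-1)f_0\,ds=(A-1)f_0-\pi(a_{-n})(A-1)f_0 .
\]
The last term tends weakly to $0$ by mixing. The graph of $U$ is weakly closed, so $U\varphi=(A-1)f_0$.

Now let $y(s)=\pi(a_{-s})S_{e^s}f_0=e^s\int_0^1\pi(u_ta_{-s})f_0\,dt$. Its derivative is $y'(s)=-\pi(a_{-s})S_{e^s}U\varphi$, which has norm at most $2\|\varphi\|_2$.
\end{proof}

\begin{prop}\label{dich}
Let $f\in W_0^\infty(X)$, and suppose that $T^{-1/2}\|S_Tf\|_2\to0$. Then
\begin{equation}\label{bdd}
\sup_{T>0}\|S_T(f-f_0)\|_2\le8\|\bU f\|_2 .
\end{equation}
Hence $f-f_0$ is an $L^2$ coboundary, and $\|S_Tf\|_2=O(\log T)$.
\end{prop}
\begin{proof}
By orthogonality we may replace $f$ by its projection to a bounded part of $(-\infty,-\frac14]$ or of $[\frac34,\infty)$. Put
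\[
w_f(s)=Y_{e^s}(\one_{[0,1]},f)=e^{s/2}\int_0^1\pi(u_ta_{-s})f\,dt .
\]
Then $w_f'=w_{(1/2-A)f}$. Since $(A-\frac12)^2=\Omega+\frac14-U\bU$, the function $w=w_f$ satisfies
\begin{equation}\label{ode}
w''=(\Omega+\tfrac14)w-R,\qquad R(s)=e^{-s/2}\pi(a_{-s})(\pi(u_{e^s})-1)\bU f .
\end{equation}
Note that $\|R(s)\|_2\le2e^{-s/2}\|\bU f\|_2$. We must show that $\|w(s)\|_2\le8e^{-s/2}\|\bU f\|_2$.

Suppose first that $\Omega+\frac14=-r^2$ with an operator $r\ge0$. A solution of \eqref{ode} is
\[
w_*(s)=-\int_s^\infty\frac{\sin(r(s'-s))}{r}R(s')\,ds',
\]
and it obeys the required bound. The difference $v=w-w_*$ solves the homogeneous equation and tends to $0$ at $+\infty$. Letting $s\to\infty$ in the identity $v(s_0)=2\cos(rs)v(s_0+s)-v(s_0+2s)$ gives $v=0$.

Suppose next that $\Omega+\frac14=r^2$ with $r\ge1$. A solution of \eqref{ode} is
\[
w_*(s)=\int_\R(2r)^{-1}e^{-r|s-s'|}R(s')\,ds',
\]
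and it again obeys the required bound. As $\|w(s)\|_2\le e^{s/2}\|f\|_2$, the difference $v=w-w_*$ is $O(e^{|s|/2})$. The identity $2\cosh(rs)v(s_0)=v(s_0+s)+v(s_0-s)$ then gives $v=0$.

This proves \eqref{bdd}. A function with $L^2$-bounded ergodic integrals is an $L^2$ coboundary, by the Gottschalk--Hedlund argument. The last claim follows from Lemma \ref{ker}.
\end{proof}

\begin{lem}\label{sph}
A nonzero $K$-invariant $f\in W_0^\infty(X)$ does not satisfy \textup{(b)}.
\end{lem}
\begin{proof}
The function $f$ is fixed by the rotations of $H$. So it lies in a direct integral of spherical principal series of $H$, and $f_0=0$. If (b) held, then $f$ would be an $L^2$ coboundary by Proposition \ref{dich}, and so would almost every component of $f$. In the line model of a spherical principal series, $u_t$ acts on $L^2(\R)$ by translation and the spherical vector is $(1+x^2)^{-1/2-ir}$, with $r\in\R$. As $x\to+\infty$, a primitive of this function is $c+c'x^{-2ir}+o(1)$ with $c'\ne0$ if $r\neq0$, and $\log x+O(1)$ if $r=0$. It is never square integrable.
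\end{proof}

\subsection{Measurable transfer functions}
The part $f_0$ may have unbounded ergodic integrals. We show that this cannot happen for a measurable coboundary. There is no assumption on the height here.

\begin{prop}\label{liv}
If $f\in W_0^\infty(X)$ satisfies \textup{(b)} and is a measurable coboundary, then it is an $L^2$ coboundary.
\end{prop}
\begin{proof}
By Proposition \ref{dich}, $f_0$ has a measurable transfer function $h$, and it suffices to show that $h\in L^2(X)$. Clearly $\|\pi(u_t)h-h\|_2\le|t|\|f_0\|_2$. We prove a similar bound for $\bar u_t$.

Let $\varphi$ be as in Lemma \ref{ker}, and put $c(s)=\int_0^s\pi(a_r)\varphi\,dr$. The function $\pi(a_s)h-h$ is a transfer function for
\[
e^{-s}\pi(a_s)f_0-f_0=\int_0^se^{-r}\pi(a_r)(A-1)f_0\,dr=Uc(s).
\]
By ergodicity of $u_t$, the difference $\pi(a_s)h-h-c(s)$ is a constant function. Applying $\pi(\bar u_t)-1$ to it, we find
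\[
(\pi(\bar u_t)-1)h=\pi(a_s)(\pi(\bar u_{e^st})-1)h-\int_0^s\pi(a_r)(\pi(\bar u_{e^rt})-1)\varphi\,dr .
\]
Let $s\to-\infty$. The first term on the right tends to $0$ in measure, and the second has $L^2$ norm at most $|t|\|\bU\varphi\|_2$. By Fatou's lemma, $\|\pi(\bar u_t)h-h\|_2\le|t|\|\bU\varphi\|_2$.

Both bounds pass to the truncations $\max(-n,\min(h,n))$. By \eqref{poinc} these truncations have uniformly bounded variance. Therefore $\iint|h(x)-h(x')|^2\,d\mu\,d\mu<\infty$, and $h\in L^2(X)$.
\end{proof}

\section{Deviations of almost every orbit}\label{s:dev}
In this section we prove Theorem \ref{A}. By Proposition \ref{dich} and Lemma \ref{ker}, condition (b) is equivalent to \eqref{bdd}, which is a closed condition on $f$. By Lemma \ref{sph}, the subspace defined by (b) meets the infinite-dimensional space of $K$-invariant functions only in $0$. If (b) fails, then Proposition \ref{dich} gives
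\begin{equation}\label{large}
\limsup_{T\to\infty}T^{-1/2}\|S_Tf\|_2>0 .
\end{equation}
It remains to compute the exponent under this assumption.

\subsection{The upper bound}
This part is classical. By \eqref{temp}, $\|S_Tf\|_2^2\ll T^{1+\epsilon}$. An interval $[0,n]$ with integer $n\le2^j$ is a union of at most $j+1$ dyadic intervals. Hence
\[
\Bigl\|\max_{n\le2^j}|S_nf|\Bigr\|_2^2\ll j^22^{j(1+\epsilon)},
\]
and the Borel--Cantelli lemma gives $S_nf(x)=O(n^{1/2+\epsilon})$ almost everywhere. The integral of $|f(xu_t)|$ over $[n,n+1]$ is $o(n^{1/2})$ almost everywhere, by the ergodic theorem for $(S_1|f|)^2$.

\subsection{The lower bound}
The variance may be carried by a rare event. We show that such an event is nevertheless seen, on a correspondingly longer orbit segment.

Fix $0<\epsilon<\frac1{100}$ and a nonzero smooth $\psi\ge0$ supported in $[0,1]$. There are arbitrarily large $L$ such that $F=Y_L(\psi,f)$ satisfies
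\begin{equation}\label{Fbig}
\|F\|_2\ge L^{-\epsilon}.
\end{equation}
Indeed, let $\varsigma$ be the spectral measure of $f$ for the flow. Then $\|F\|_2^2\gg L\,\varsigma([-1/L,1/L])$. If \eqref{Fbig} failed for all large $L$, we would have
\[
\|S_Tf\|_2^2\ll\int\min(T^2,\xi^{-2})\,d\varsigma(\xi)\ll T^{1-2\epsilon},
\]
contrary to \eqref{large}.

Take such an $L$, and let $\lambda_i=2^{i-1}L^{-\epsilon}$ for $i\ge0$. By \eqref{Fbig},
\[
\sum_{i\ge0}\lambda_i^2\,\mu\{|F|\ge\lambda_i\}\gg L^{-2\epsilon}.
\]
So some $\lambda=\lambda_i$ satisfies $\lambda^2\mu\{|F|\ge\lambda\}\gg2^{-\epsilon i}L^{-2\epsilon}$. Put $\Lambda=\lambda\sqrt L$. Then $L\ll\Lambda^3$ and $2^i\le2\Lambda$, whence
\[
\mu\{|F|\ge\lambda\}\gg\lambda^{-2}\Lambda^{-7\epsilon}.
\]

Fix a smooth $\theta:\R\to[0,1]$ that vanishes on $[-\frac12,\frac12]$ and equals $1$ outside $(-1,1)$. Let $\Theta=\theta(F/\lambda)$. By Lemma \ref{der},
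\[
\int\Theta\,d\mu\gg\lambda^{-2}\Lambda^{-7\epsilon},\qquad\|\Theta\|_{1,2}\ll\lambda^{-1}\|F\|_{1,2}\ll\lambda^{-1}\Lambda^{3\epsilon}.
\]
Take $N=\lceil\lambda^2\Lambda^{30\epsilon}\rceil$, so that $NL\asymp\Lambda^{2+30\epsilon}$ and $N^\epsilon\ll\Lambda^{3\epsilon}$. By \eqref{temp}, the sum $\sum_{0\le j<N}\pi(u_j)\Theta$ has variance $O(N^{1+\epsilon}\lambda^{-2}\Lambda^{6\epsilon})$. By Chebyshev's inequality, it vanishes on a set of measure
\[
\ll N^{-1+\epsilon}\lambda^2\Lambda^{20\epsilon}\ll\Lambda^{-7\epsilon}.
\]
Outside this set, $|\pi(u_j)F|\ge\lambda/2$ for some $0\le j<N$. Now
\[
\pi(u_j)F=L^{-1/2}\pi(a_{-\log L})\int\psi(t/L-j)\pi(u_t)f\,dt .
\]
Integration by parts bounds the last integral by $\|\psi'\|_1\sup_{0\le t\le NL}|S_tf|$. We conclude that
\[
\sup_{0\le t\le NL}|S_tf|\gg\Lambda\gg(NL)^{1/(2+30\epsilon)}
\]
on a set whose measure tends to $1$ along our sequence of $L$. Almost every point lies in infinitely many of these sets, so the upper limit in (a) is at least $1/(2+30\epsilon)$ almost everywhere. Letting $\epsilon\to0$ along a sequence completes the proof of Theorem \ref{A}. \qed

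\section{Shearing and moments}\label{s:mom}
Throughout this section $d\ge3$ and $k=2\lfloor(d+1)/2\rfloor$, so that $4\le k\le d+1$. By \eqref{oh} with $\frac13<\gamma<\frac12$, the correlations $\langle\pi(u_t)f,f\rangle$ are integrable. Hence \eqref{var} gives
\begin{equation}\label{varlim}
\|Y_T(\psi,f)\|_2\ll\|\psi\|_2\,\mathcal S(f),\qquad\lim_{T\to\infty}\|Y_T(\psi,f)\|_2=\|\psi\|_2\,\sigma(f).
\end{equation}
In particular $\sigma$ is a seminorm bounded by a multiple of $\mathcal S$, and (a) holds if and only if $\sigma(f)>0$.

\subsection{Shearing along the centralizer}
Choose an eigenvector $Z_d$ of $\ad(2A)$ with eigenvalue $-d$, and define $Z_{l-1}=[Z_l,U]$ for $l=d,\dots,1$. Then $Z=Z_0$ is nonzero, has eigenvalue $d$ and commutes with $U$. For a real polynomial $P$ of degree at most $d$, put $Z_P=\sum_lP^{(l)}(0)Z_l$. Taylor's formula gives
\begin{equation}\label{shear}
\Ad(u_{-t})Z_P=P(t)Z+\sum_{l=1}^dP^{(l)}(t)Z_l .
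\end{equation}
Thus a displacement in the direction $Z_P$ shears the orbit along $Z$ by the amount $P(t)$, up to terms involving derivatives of $P$.

Let $\mathcal D_m=Z^mC_b^\infty(X)$. These spaces decrease with $m$, and for $m\geq1$ they lie in $W_0^\infty(X)$. The eigenvalues of $\ad(2A)$ lie in $[-d,d]$, so $(\ad Z)^3=0$. For $V\in\mathfrak g$ it follows that $VZ^m=\sum_{j\le2}\binom mjZ^{m-j}(-\ad Z)^jV$, and so
\begin{equation}\label{loss}
\mathfrak g\,\mathcal D_m\subset\mathcal D_{m-2}.
\end{equation}

\begin{lem}[Shearing]\label{iso}
Let $2\le q\le d+1$, $n\ge1$, $C>0$ and $f\in\mathcal D_{3n}$. Suppose that $1\le L\le T$, that $t_1,\dots,t_q\in[-CT,CT]$, and that $|t_1-t_i|\ge L$ for all $i\ne1$. Then
\[
\Bigl|\int_X\prod_{i=1}^q\pi(u_{t_i})f\,d\mu\Bigr|\ll\Bigl(\frac{T^{q-2}}{L^{q-1}}\Bigr)^n .
\]
\end{lem}
\begin{proof}
Write $I(f_1,\dots,f_q)=\int\prod_i\pi(u_{t_i})f_i\,d\mu$ for $f_i\in C_b^\infty(X)$. Take
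\[
P(t)=\prod_{i=2}^q\frac{t-t_i}{t_1-t_i}.
\]
Then $P(t_1)=1$ and $P(t_i)=0$ for $i\ne1$. Moreover $|P^{(l)}(t_i)|\ll T^{q-2}/L^{q-1}$ for all $i$ and all $l\ge1$. The $Z_P$-derivative of $\prod_i\pi(u_{t_i})f_i$ has integral zero. By \eqref{shear}, this says that
\[
I(Zf_1,f_2,\dots,f_q)=-\sum_{i=1}^q\sum_{l=1}^dP^{(l)}(t_i)\,I(f_1,\dots,Z_lf_i,\dots,f_q).
\]
If $f_1\in\mathcal D_{m-1}$, then by \eqref{loss} the first entry of each term on the right lies in $\mathcal D_{m-3}$. We may therefore apply the identity $n$ times, starting from $I(f,\dots,f)$. This produces a bounded number of terms. Each is a product of $n$ coefficients $P^{(l)}(t_i)$ and an integral of bounded functions that do not depend on the $t_i$, translated by the $u_{t_i}$.
\end{proof}

\subsection{The square function}
Lemma \ref{iso} is only useful for times that are very far apart. We reach the shorter distances by an induction on scales, in which Lemma \ref{avg} provides the gain.

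\begin{prop}\label{mom}
There is $m$ such that for all $f\in\mathcal D_m$, $\psi\in C_c^\infty(\R)$ and $1\le q\le k$,
\[
\lim_{T\to\infty}\int_XY_T(\psi,f)^q\,d\mu=\gamma_q\bigl(\sigma(f)\|\psi\|_2\bigr)^q .
\]
\end{prop}
\begin{proof}
The case $q=1$ is trivial, so let $q\ge2$. All bounds below are uniform for $\psi$ in a bounded subset of $C_c^\infty(\R)$.

\smallskip\noindent\emph{Step 1: decomposition into blocks.}
Put $N=T^{1/(2k)}$ and $L=T/N$. Fix $\chi\in C_c^\infty((-1,1))$ with $\chi\ge0$ and $\sum_{j\in\Z}\chi(s-j)=1$. Let
\[
\psi_j(s)=\psi((s+j)/N)\chi(s),\qquad F_j=Y_L(\psi_j,f),\qquad B_j=\pi(u_j)F_j .
\]
The $\psi_j$ stay in a bounded subset of $C_c^\infty(\R)$, and they vanish for $j$ outside a set $J$ with $|J|\asymp N$. We have
\[
Y_T(\psi,f)=\pi(a_{-\log N})\,N^{-1/2}\sum_{j\in J}B_j .
\]
The block $B_j$ involves the times $t\in((j-1)L,(j+1)L)$.

To a tuple $(j_1,\dots,j_q)$ attach the graph on $\{1,\dots,q\}$ in which $i$ and $i'$ are joined when $|j_i-j_{i'}|\le2$. If a vertex is isolated, then its time is at distance at least $L$ from the other times. Lemma \ref{iso} applies, with $T^{q-2}/L^{q-1}=N^{q-1}/T\le T^{-1/2}$. Take $n=k+2$ and $m\ge3n$. The tuples with an isolated vertex then contribute $O(T^{-q/2}\,T^q\,T^{-n/2})=O(T^{-1})$ in total. Hence
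\begin{equation}\label{expand}
\int Y_T(\psi,f)^q\,d\mu=N^{-q/2}{\sum}'\int B_{j_1}\cdots B_{j_q}\,d\mu+O(T^{-1}),
\end{equation}
where the sum is over the tuples with no isolated vertex.

\smallskip\noindent\emph{Step 2: boundedness in $L^k$.}
For $\beta\ge0$, let $\mathsf P(\beta)$ be the statement that, for some $m$,
\[
\|Y_T(\psi,f)\|_k\ll T^\beta\qquad\text{for all }f\in\mathcal D_m,\ T\ge1,
\]
uniformly for $\psi$ in bounded sets. Since $f$ is bounded, $\mathsf P(\frac12)$ holds.

Assume $\mathsf P(\beta)$. After increasing $m$, we get $\|F_j\|_{1,k}\ll L^\beta$ from Lemma \ref{der} and \eqref{loss}. In \eqref{expand}, group the tuples by the connected components of their graphs. The indices in a component of size $e\ge2$ are within $2q$ of each other. Summing over them gives, pointwise, at most a constant times $\sum_j|B_j|^e\le(\sum_jB_j^2)^{e/2}$. With $q=k$ we obtain the square function estimate
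\begin{equation}\label{sq}
\|Y_T(\psi,f)\|_k^2\ll1+\Bigl\|\frac1N\sum_j\pi(u_j)F_j^2\Bigr\|_{k/2}.
\end{equation}
Here $\int F_j^2\,d\mu\ll1$ by \eqref{varlim}, and $\|F_j^2\|_{1,k/2}\ll L^{2\beta}$ by H\"older's inequality. Apply Lemma \ref{avg}, with $p=k/2$, to the functions $F_j^2-\int F_j^2\,d\mu$. The right side of \eqref{sq} is then $O(1+N^{-c}L^{2\beta})$. Thus $\mathsf P(\beta)$ implies $\mathsf P(\max\{0,\beta-c/(4k)\})$, and after finitely many steps we reach $\mathsf P(0)$.

\smallskip\noindent\emph{Step 3: the limit.}
Increasing $m$ once more, we have $\|F_j\|_{1,k}\ll1$. Each integral on the right of \eqref{expand} is therefore $O(1)$. The number of tuples whose graph has $b$ components is $O(N^b)$. If $q$ is odd, then $b\le(q-1)/2$ and the limit is $0$.

Let $q$ be even, and put
\[
V=\frac1N\sum_{|j-j'|\le2}B_jB_{j'}.
\]
There are $\gamma_q$ pairings of $\{1,\dots,q\}$. Expand $V^{q/2}$ once for each of them. Every tuple whose graph consists of $q/2$ disjoint edges appears exactly once, and all other tuples that appear have fewer than $q/2$ components. Hence
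\[
\int Y_T(\psi,f)^q\,d\mu=\gamma_q\int V^{q/2}\,d\mu+O(N^{-1}).
\]
The case $q=2$ and \eqref{varlim} show that $\int V\,d\mu\to\sigma(f)^2\|\psi\|_2^2$. For each $|e|\le2$ we have $B_jB_{j+e}=\pi(u_j)\bigl(F_j\cdot\pi(u_e)F_{j+e}\bigr)$, and the functions in brackets are bounded in the norm $\|\cdot\|_{1,k/2}$. By Lemma \ref{avg}, $V-\int V\,d\mu\to0$ in $L^{k/2}$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
It remains to pass from $Z$-derivatives to arbitrary functions.

\begin{lem}\label{dense}
For every $m\geq1$, the space $\mathcal D_m$ is dense in $W_0^\infty(X)$ for the seminorm $\sigma$.
\end{lem}
\begin{proof}
By truncating and then convolving, we see that the functions of mean zero in $C_b^\infty(X)$ are $\mathcal S$-dense. Let $f$ be one of them. Put $v_s=\exp(sZ)$ and $M_R=R^{-1}\int_0^R\pi(v_s)\,ds$. Then
\[
(1-M_R)f=-Z\int_0^R(1-s/R)\pi(v_s)f\,ds,
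\]
so $(1-M_R)^mf\in\mathcal D_m$. Since $v_s$ commutes with $u_t$, the operator $M_R$ does not increase $\sigma$. Hence $\sigma(f-(1-M_R)^mf)\le2^m\sigma(M_Rf)$. It suffices to show that the right side of
\[
\sigma(M_Rf)^2\le2\int_\R\Bigl(\frac1R\int_0^R|\langle\pi(u_tv_s)f,f\rangle|\,ds\Bigr)dt
\]
tends to $0$ as $R\to\infty$. For fixed $t$ the inner average is bounded by $\|f\|_2^2$, and it tends to $0$ by \eqref{oh}. We need an integrable bound for $|t|\ge1$.

Choose a matrix entry $Q(s)$ of $\Ad(u_tv_s)$ with $|Q(0)|\asymp|t|^d$. It is a polynomial in $s$ of degree at most $2$, so $Q(s)/Q(0)$ is a product of at most two factors $1-s/z$ with $z\in\mathbf C\setminus\{0\}$. Fix $\frac13<\gamma<\frac12$. The average of $|1-s/z|^{-2\gamma}$ over $[0,R]$ is bounded uniformly in $z$ and $R$. Indeed, for $|z|\ge2R$ the integrand is at most $2$, and otherwise the average is $O(|z|^{2\gamma}R^{-2\gamma})$. By \eqref{oh} and the Cauchy--Schwarz inequality, the inner average is $O(|Q(0)|^{-\gamma})=O(|t|^{-d\gamma})$. As $d\gamma>1$, dominated convergence applies.
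\end{proof}

Let $\nu$ be the weak limit of the laws of $Y_T(\one_{[0,1]},f)$ along a sequence $T\to\infty$, and let $m$ be as in Proposition \ref{mom}. Choose $f_i\in\mathcal D_m$ with $\sigma(f-f_i)\to0$, and $\psi_i\in C_c^\infty(\R)$ converging to $\one_{[0,1]}$ in $L^2$. By \eqref{varlim},
\begin{equation}\label{approx}
\lim_{i\to\infty}\limsup_{T\to\infty}\|Y_T(\one_{[0,1]},f)-Y_T(\psi_i,f_i)\|_2=0 .
\end{equation}
Pass to a subsequence along which, for every $i$, the laws of $Y_T(\psi_i,f_i)$ converge to some $\nu_i$. Put $\sigma_i=\sigma(f_i)\|\psi_i\|_2$, so that $\sigma_i\to\sigma(f)$. By Proposition \ref{mom}, the $q$-th moment of $\nu_i$ equals $\gamma_q\sigma_i^q$ for $q<k$, and it is at most $\gamma_k\sigma_i^k$ for $q=k$. By \eqref{approx}, $\nu_i\to\nu$ weakly. The $k$-th moments of the $\nu_i$ are bounded, so the lower moments converge. Fatou's lemma gives the bound for the $k$-th moment of $\nu$. \qed

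\section{Measurable coboundaries}\label{s:cob}
\subsection{Proof of Theorem \ref{D}}
Suppose that $f$ has a measurable transfer function $h$. Then $T^{-1/2}S_Tf=T^{-1/2}(\pi(u_T)h-h)$ tends to $0$ in measure. The only limit law is therefore the point mass at $0$. Theorem \ref{B} with $q=2<k$ gives $\sigma(f)=0$, so $f$ satisfies (b). By Proposition \ref{liv}, $f$ is an $L^2$ coboundary. \qed

\subsection{An example of height two}\label{s:ex}
Let $G=SL(n,\R)$ with $n\ge3$, and let $\Gamma=SL(n,\Z)$. Identify $\Gamma g$ with the lattice $\Z^ng$ of row vectors. Let $U=E_{21}$, so that $d=2$ and $wu_t=(w_1+tw_2,w_2,\dots,w_n)$.

\begin{prop}
There is $f\in W_0^\infty(X)$ that is a measurable coboundary but has no integrable transfer function. It satisfies \textup{(a)}.
\end{prop}
\begin{proof}
Choose a smooth function $\phi$ on $\R^n$, supported in the ball of radius $\frac14$ about $e_1$ and equal to $1$ near $e_1$. For a lattice $x$ put
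\[
f(x)=\sum_{w\in x}\partial_1\phi(w),\qquad h(x)=\sum_{w\in x}\frac{\phi(w)}{w_2}.
\]
The derivatives of $f$ are again sums over $x\setminus\{0\}$ of bounded compactly supported functions. Such sums lie in $L^2(X)$ for $n\ge3$, and their mean is the integral over $\R^n$ \cite{Ro}. Hence $f\in W_0^\infty(X)$.

Almost every lattice has no nonzero vector with $w_2=0$, and for such a lattice $h$ is a finite sum. Since $\frac{d}{dt}\phi(wu_t)=w_2\,\partial_1\phi(wu_t)$, the function $h$ is a transfer function for $f$. For $g$ near the identity we have $h(\Z^ng)=1/g_{12}$, which is not integrable. By ergodicity, every transfer function differs from $h$ by a constant. Finally, Proposition \ref{liv} excludes (b).
\end{proof}

For this function the ergodic integrals are bounded in probability, although almost every orbit has deviation exponent $\frac12$. Thus Theorem \ref{A} covers a case in which the conclusions of Corollary \ref{C} and Theorem \ref{D} fail.

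\end{document}
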